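\documentclass[12pt]{amsart}
\usepackage[totalwidth=14cm,totalheight=21cm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title[Symmetry of solutions of low Morse index]{On the symmetry of solutions of low Morse index of semilinear elliptic equations without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the symmetry of possibly sign-changing solutions of
$\Delta u+f(|x|,u)=0$ under a bound on their Morse index, with no convexity
assumption on $f$ or on its derivative. In a ball or an annulus of $\R^N$ we
prove that a solution of index at most $N-3$ is foliated Schwarz symmetric. In
particular, the convexity hypothesis in Pacella's theorem on solutions of index
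one is superfluous when $N\geq 4$. In the whole space we show that a bound state
of an autonomous equation with index at most $N-2$ is radial and does not change
sign. For arbitrary gradient systems, cooperative or not, we prove that a
solution of index $k\le N-3$ in a ball or an annulus is invariant under a copy of
$O(N-k)$, and that a bound state of index one in $\R^N$, $N\geq3$, is radial.
\end{abstract}

\maketitle

\section{INTRODUCTION AND PRELIMINARIES}

A solution of a rotationally invariant variational problem need not be radial,
but one expects it to keep part of the symmetry when it has few unstable
directions. We consider the gradient system
\begin{equation}\label{system}
\Delta u+\nabla_uF(|x|,u)=0,\qquad u:B\longrightarrow\R^m,
\end{equation}
where $B\subset\R^N$ and $\nabla_uF$, $D^2_uF$ are continuous. When $m=1$ we
write $f=\partial_uF$. We work in one of two settings.

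\smallskip
{\it The bounded case.} $B$ is a ball or an annulus centered at the origin and
$u$ is a bounded weak solution with zero Dirichlet or zero Neumann data. We put
$\HH=H^1_0(B,\R^m)$ or $\HH=H^1(B,\R^m)$ accordingly. By elliptic regularity,
$u\in C^1(\overline B)\cap H^2(B)$.

\smallskip
{\it The entire case.} $B=\R^N$, the function $F$ does not depend on $x$,
$\nabla F(0)=0$ and $D^2F(0)$ is negative definite. The solution $u$ is a
{\it bound state}, that is, a nonzero bounded solution tending to $0$ at
infinity. We put $\HH=H^1(\R^N,\R^m)$. It is standard that $u$ and $\nabla u$
decay exponentially and that $(1+|x|)D^2u\in L^2$.

\smallskip
Set $V=D^2_uF(|x|,u)$. The linearized operator is $L=\Delta+V$ and its bilinear
form is
$$Q(\varphi,\eta)=\int_B\langle\nabla\varphi,\nabla\eta\rangle
-\langle V\varphi,\eta\rangle\,dx,\qquad \varphi,\eta\in\HH .$$
We abbreviate $Q(\varphi,\varphi)$ to $Q(\varphi)$. The eigenfunctions of $-L$
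with negative eigenvalue span a finite dimensional space $\mathcal N$, whose
elements decay exponentially in the entire case. The {\it Morse index} of $u$ is
$\ind(u)=\dim\mathcal N$. For example, a local minimizer of the energy under $p$
independent integral constraints solves a system (\ref{system}) and has index at
most $p$. We call $\varphi\in\HH$ a {\it Jacobi function} if $Q(\varphi,\eta)=0$
for all $\eta\in\HH$. Jacobi functions are $L^2$-orthogonal to $\mathcal N$, and
the spectral theorem gives:
\begin{equation}\label{stability}
\varphi\perp\mathcal N\ \Longrightarrow\ Q(\varphi)\geq0,
\quad\text{with equality only for Jacobi functions.}
\end{equation}
If $X$ is a Killing field of $\R^N$ whose flow preserves the problem, this flow
carries $u$ through solutions, so $X\cdot\nabla u$ is a Jacobi function. This
applies to the rotations about the origin in the bounded case, and to all
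rotations and translations in the entire case.

A real function is {\it foliated Schwarz symmetric} if, for some unit vector
$e$, it depends only on $|x|$ and on the angle between $x$ and $e$, and is
nonincreasing in this angle.

Stable solutions of scalar equations in a ball or an annulus are radial
(cf.~\cite{AB}). The moving plane method \cite{GNN} treats positive solutions in
a ball when $f$ is nonincreasing in $|x|$. Beyond these cases, symmetry was first
derived from the Morse index by Pacella \cite{P}: if $f$ is strictly convex in
$u$, then solutions of index one are axially symmetric. Pacella and Weth
\cite{PW} proved foliated Schwarz symmetry for solutions of index at most $N$
when $\partial_uf$ is convex in $u$. Their method was carried over to unbounded
domains by Gladiali, Pacella and Weth \cite{GPW} and to cooperative systems by
Damascelli and Pacella \cite{DP}; see the survey \cite{W} and the book
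\cite{DPbook}. In all these works, convexity is what allows one to compare $L$
with the operator annihilating the difference of $u$ and one of its reflections.
It fails for such basic examples as the Cahn--Hilliard nonlinearity
$u-u^3+\lambda$ and the cubic-quintic nonlinearity $-u+\lambda u^3-u^5$.
Convexity is not needed for {\it global} minimizers, by the work of Lopes
\cite{Lo}, Bartsch, Weth and Willem \cite{BWW}, Mari\c s \cite{M} and Byeon,
Jeanjean and Mari\c s \cite{BJM}, but their reflection and polarization arguments
say nothing about local minimizers or general saddle points. To our knowledge it
has remained open whether a positive bound on the index forces axial symmetry
when convexity is dropped. We show here that it does.

Our approach comes from the theory of stable constant mean curvature surfaces. To
classify the compact ones in $\mathbb S^2\times\R$, Souam \cite[Theorem 4.1]{S}
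chooses an axis adapted to the surface and shows that stability forces the Jacobi
function of the rotations about it to vanish. Related arguments had appeared in
\cite{RV,HMRR}. In the same paper he bounds the genus by balancing a vector
valued test function, after Hersch \cite{H}, and adding the stability
inequalities of its components. He also locates the second eigenvalue of
rotational spheres by splitting under symmetries and recognizing Jacobi functions
as ground states \cite[Theorems 3.1 and 2.2]{S}. The first of these arguments
counts nodal domains with the Jordan curve theorem, and so is confined to
dimension two. We replace the count by the second argument: the rotational Jacobi
functions are assembled into a vector valued test function, and the axis is
chosen so as to balance it.

In Section 2 we construct this test function. Its components are the derivatives
of $u$ along the conformal vector fields of the spheres around the axis. The idea
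of summing a second variation over these fields is due to Lawson and Simons
\cite{LS}. It was applied to harmonic maps by Xin \cite{X} and to stable
Ginzburg--Landau solutions on spheres by Cheng \cite{C}.

In Section 3 we choose the axis and obtain the results on systems
(Theorem \ref{thm:systems}). They give, for all solutions of index $k$, the
symmetry proved in \cite{M} for global minimizers under $k$ constraints, provided
the spheres around the axis have dimension at least two.

In Section 4 we prove that, in the bounded case, a scalar solution of index at
most $N-3$ is foliated Schwarz symmetric, whatever the nonlinearity
(Theorem \ref{thm:ball}). This settles the question for solutions of index one
when $N\geq4$. We do not settle it in balls and annuli of dimension $2$ or $3$,
and we do not reach the indices $N-2$, $N-1$ and $N$, which \cite{PW} covers
under convexity.

In Section 5 we treat the entire case, where a scalar bound state of index at
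most $N-2$ turns out to be radial and of one sign (Theorem \ref{thm:entire}).
Here the case of index one is settled in every dimension $N\geq 2$.

\section{JACOBI FUNCTIONS AND CONFORMAL VECTOR FIELDS}

Let $W\subset\R^N$ be a linear subspace of dimension $d\geq3$, let $\pi_W$ be the
orthogonal projection onto $W$, and let $a\in W$. In the bounded case we always
take $a=0$. Put
$$y=\pi_Wx-a,\qquad \rho=|y|,\qquad \theta=y/\rho\in\mathbb S^{d-1}.$$
The set $\{\rho=0\}$ is the {\it axis}. We say that $u$ is
{\it $(W,a)$-symmetric} if it does not depend on $\theta$, that is, if it is a
function of $\rho$ and of $x-\pi_Wx$. For $a=0$ this means that $u$ is invariant
under $O(W)$, acting trivially on $W^\perp$.

Fix an orthonormal basis of $W$, indexed by Greek letters. The rotations about
the axis give the Jacobi functions
$w_{\alpha\beta}=y_\alpha\partial_\beta u-y_\beta\partial_\alpha u$. We set
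\begin{equation}\label{Z}
Z_\beta=\sum_\alpha\theta_\alpha w_{\alpha\beta}
=\rho\,\partial_\beta u-\theta_\beta\,(y\cdot\nabla u).
\end{equation}
Thus $Z=(Z_\beta)$ is the gradient of $u$ with respect to the variable
$\theta\in\mathbb S^{d-1}$. In particular
\begin{equation}\label{tangent}
\sum_\beta\theta_\beta Z_\beta=0,\qquad
w_{\alpha\beta}=\theta_\alpha Z_\beta-\theta_\beta Z_\alpha .
\end{equation}
We denote by $\Delta_S$ the Laplacian in the variable $\theta$.

\begin{proposition}\label{prop:trace}
The functions $Z_\beta$ belong to $\HH$ and, for every $\eta\in\HH$,
\begin{equation}\label{LZ}
Q(Z_\beta,\eta)=-\int_B\rho^{-2}
\big\langle(d-3)Z_\beta-2\theta_\beta\Delta_Su,\ \eta\big\rangle\,dx.
\end{equation}
If all the $Z_\beta$ are orthogonal to $\mathcal N$, then $u$ is
$(W,a)$-symmetric.
\end{proposition}

\begin{proof}
As the axis has codimension $d\geq3$, Hardy's inequality gives
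$\|\varphi/\rho\|_{L^2}\leq C\|\varphi\|_{H^1}$ on $H^1(B)$. Hence multiplication
by $\theta_\alpha$ maps $\HH$ into itself, and $Z_\beta\in\HH$. Moreover the
elements of $\HH$ vanishing near the axis are dense in $\HH$. Since
$$\rho^{-2}\big(|Z|+|\Delta_Su|\big)\leq C\big(|D^2u|+|\nabla u|/\rho\big)\in L^2,$$
both sides of (\ref{LZ}) are continuous in $\eta$, and we may assume that $\eta$
vanishes near the axis.

For a Jacobi function $w$ we have $Q(w,\theta_\alpha\eta)=0$, and therefore
\begin{align*}
Q(\theta_\alpha w,\eta)
&=\int_B\langle w,\nabla\theta_\alpha\cdot\nabla\eta\rangle
-\langle\nabla\theta_\alpha\cdot\nabla w,\eta\rangle\\
&=-\int_B\langle2\nabla\theta_\alpha\cdot\nabla w+w\,\Delta\theta_\alpha,\ \eta\rangle .
\end{align*}
There is no boundary term, because in the bounded case $\theta_\alpha$ is
homogeneous of degree $0$ and so has zero normal derivative on $\partial B$. We
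take $w=w_{\alpha\beta}$ and sum over $\alpha$. From
$\Delta\theta_\alpha=-(d-1)\rho^{-2}\theta_\alpha$ we get
$$\sum_\alpha w_{\alpha\beta}\,\Delta\theta_\alpha=-(d-1)\rho^{-2}Z_\beta .$$
Let $t^1,\dots,t^{d-1}\in W$ be an orthonormal basis of the tangent space to
$\mathbb S^{d-1}$ at $\theta$, and let $D_i$ denote differentiation along $t^i$.
Then $D_i\theta=t^i$ and $\sum_{i,\alpha}t^i_\alpha D_iZ_\alpha=\Delta_Su$. Using
(\ref{tangent}) we find
\begin{align*}
\rho^2\sum_\alpha\nabla\theta_\alpha\cdot\nabla w_{\alpha\beta}
&=\sum_{i,\alpha}t^i_\alpha\,D_i(\theta_\alpha Z_\beta-\theta_\beta Z_\alpha)\\
&=(d-1)Z_\beta-Z_\beta-\theta_\beta\Delta_Su .
\end{align*}
These two identities give (\ref{LZ}).

Now take $\eta=Z_\beta$ in (\ref{LZ}) and sum over $\beta$. By (\ref{tangent})
the terms containing $\Delta_Su$ cancel, and we obtain
\begin{equation}\label{trace}
\sum_\beta Q(Z_\beta)=-(d-3)\int_B\rho^{-2}|Z|^2\,dx\leq0 .
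\end{equation}
Suppose every $Z_\beta$ is orthogonal to $\mathcal N$. By (\ref{stability}) and
(\ref{trace}) each $Q(Z_\beta)$ vanishes and each $Z_\beta$ is a Jacobi function.
So (\ref{LZ}) gives $(d-3)Z_\beta=2\theta_\beta\Delta_Su$. Multiplying by
$\theta_\beta$ and summing, we get $\Delta_Su=0$. Hence $u$ is constant on almost
every sphere around the axis, and by continuity on all of them.
\end{proof}

In the entire case the axis may escape to infinity. The conformal fields then
degenerate to a partial dilation, for which we will need the following companion
statement.

\begin{proposition}\label{prop:dilation}
In the entire case, let $W'$ be a linear subspace of dimension $j\geq2$ and put
$x'=\pi_{W'}x$. Then $x'\cdot\nabla u$ is not orthogonal to $\mathcal N$.
\end{proposition}

\begin{proof}
Let $\nabla'$ and $\Delta'$ be the gradient and the Laplacian along $W'$. The
partial derivatives of $u$ are Jacobi functions, so $L(x'\cdot\nabla u)=2\Delta'u$.
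An integration by parts gives
$$Q(x'\cdot\nabla u)=-2\int_{\R^N}\langle\Delta'u,x'\cdot\nabla u\rangle
=(2-j)\int_{\R^N}|\nabla'u|^2\leq0 .$$
If $x'\cdot\nabla u$ were orthogonal to $\mathcal N$, it would be a Jacobi
function by (\ref{stability}), and so $\Delta'u=0$. Then $u$ would be harmonic on
each translate of $W'$. As it tends to $0$ at infinity, it would vanish
identically, which is a contradiction.
\end{proof}

\section{SOLUTIONS OF LOW INDEX OF GRADIENT SYSTEMS}

We now look for an axis to which Proposition \ref{prop:trace} applies. We will
use the following topological fact, which underlies the central transversal
theorem of Dol'nikov \cite{D} and \v Zivaljevi\'c and Vre\'cica \cite{ZV}.

\begin{lemma}[\cite{D,ZV}]\label{lem:sections}
Let $E$ be a Euclidean space of dimension $d+k$ and let $G_d(E)$ be the
Grassmannian of its $d$-dimensional linear subspaces. If
$\sigma_1,\dots,\sigma_k:G_d(E)\to E$ are continuous and satisfy
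$\sigma_i(W)\in W$ for all $W$, then they have a common zero.
\end{lemma}

Indeed, $(\sigma_1,\dots,\sigma_k)$ is a section of a vector bundle of rank $dk$
over a closed manifold of dimension $dk$. The Euler number modulo $2$ of this
bundle is $1$, since for independent vectors $v_i$ the section
$(\pi_Wv_1,\dots,\pi_Wv_k)$ has exactly one zero, which is nondegenerate.

Our main result in this section is the following.

\begin{theorem}\label{thm:systems}
Let $u$ be a solution of (\ref{system}) of index $k$.

(i) In the bounded case, if $k\leq N-3$, then $u$ is invariant under $O(W)$ for
some linear subspace $W$ of dimension $N-k$.

(ii) In the entire case, if $k\leq N-2$, then $k\geq1$ and $u$ is
$(W,a)$-symmetric for some $W$ of dimension $N-k+1$ and some $a\in W$. In
particular, for $N\geq3$, every bound state of index one is radial about some
point.
\end{theorem}

For later use we prove a version that takes known symmetries into account. Let
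$W_1,\dots,W_s$, $s\geq0$, be pairwise orthogonal linear subspaces such that $u$
is invariant under $\Gamma=O(W_1)\times\dots\times O(W_s)$. Put
$$A=(W_1\oplus\dots\oplus W_s)^\perp,\qquad\ell=\dim A,$$
and let $k_0$ be the dimension of the space of $\Gamma$-invariant elements of
$\mathcal N$. Theorem \ref{thm:systems} is the case $s=0$ of the next statement.

\begin{proposition}\label{prop:axis}
(i) In the bounded case, if $k_0\leq\ell-3$, then $u$ is invariant under $O(W)$
for some $W\subset A$ of dimension $\ell-k_0$.

(ii) In the entire case, if $k_0\leq\ell-2$, then $k_0\geq1$ and $u$ is
$(W,a)$-symmetric for some $W\subset A$ of dimension $\ell-k_0+1$ and some
$a\in W$.
\end{proposition}

\begin{proof}
Let $\psi_1,\dots,\psi_{k_0}$ be a basis of the $\Gamma$-invariant elements of
$\mathcal N$. The orthogonal projection onto $\mathcal N$ commutes with $\Gamma$.
So a $\Gamma$-invariant function orthogonal to all the $\psi_i$ is orthogonal to
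$\mathcal N$. For $W\subset A$ and $a\in W$ the functions $Z_\beta$ are
$\Gamma$-invariant. Consider the vectors $b_i(W,a)\in W$ whose components are
$\int_B\langle Z_\beta,\psi_i\rangle$. By (\ref{Z}),
\begin{equation}\label{balance}
b_i(W,a)=\int_B\rho\,\big(J-(\theta\cdot J)\theta\big)\,dx,
\qquad J=\pi_W\langle\nabla u,\psi_i\rangle,
\end{equation}
and these vectors depend continuously on $(W,a)$. By Proposition \ref{prop:trace}
it suffices to make them vanish simultaneously.

(i) Apply Lemma \ref{lem:sections} to the maps $W\mapsto b_i(W,0)$ on
$G_{\ell-k_0}(A)$.

(ii) Put $d=\ell-k_0+1\geq3$. We first find the behavior of $b_i(W,a)$ as
$\lambda=|a|\to\infty$. Let $\hat a=a/\lambda$ and write
$$\pi_Wx=t\hat a+x',\qquad J=J_0\hat a+J',\qquad x',J'\in W\cap a^\perp .$$
For $|x|\leq\lambda/2$ we have
$$\rho=\lambda-t+O(|x|^2/\lambda),\qquad
\theta=-\hat a+x'/\lambda+O(|x|^2/\lambda^2).$$
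It follows that
$$\rho\big(J-(\theta\cdot J)\theta\big)
=\lambda J'+(J_0x'-tJ')+(x'\cdot J')\,\hat a+O\big(|x|^2|J|/\lambda\big).$$
This formula remains true for $|x|>\lambda/2$, where each of its terms is
$O(|x||J|)$. The Jacobi functions given by translations and rotations are
orthogonal to $\psi_i$. Hence $J'$ and $J_0x'-tJ'$ have zero integral. As $J$
decays exponentially, we get, uniformly in $W$ and $\hat a$,
\begin{equation}\label{infinity}
b_i(W,a)=\hat a\int_{\R^N}\langle x'\cdot\nabla u,\psi_i\rangle\,dx+O(1/\lambda).
\end{equation}

We use (\ref{infinity}) to compactify the set of pairs $(W,a)$. Let
$E=A\oplus\R e_0$, where $e_0$ is a new unit vector orthogonal to $A$, so that
$\dim E=d+k_0$. An element of $G_d(E)$ which does not contain $e_0$ is a graph
$$P=\{v-(a\cdot v)e_0:\ v\in W\}$$
for a unique pair $W\in G_d(A)$, $a\in W$. Let $\iota:W\to P$ be the linear
isometry which is the identity on $W\cap a^\perp$ and sends $a$ to
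$(a-|a|^2e_0)/\sqrt{1+|a|^2}$. It depends continuously on $(W,a)$, also at $a=0$.
We define
$$\sigma_i(P)=\iota\big(b_i(W,a)\big).$$
An element of $G_d(E)$ which contains $e_0$ has the form $P=W'\oplus\R e_0$ with
$W'\in G_{d-1}(A)$, and we define
$$\sigma_i(P)=-e_0\int_{\R^N}\langle\pi_{W'}x\cdot\nabla u,\psi_i\rangle\,dx.$$
If a sequence of graphs converges to $W'\oplus\R e_0$, then $|a|\to\infty$,
$W\cap a^\perp\to W'$ and $\iota(\hat a)\to-e_0$. So (\ref{infinity}) shows that
each $\sigma_i$ is continuous on $G_d(E)$.

By Lemma \ref{lem:sections} the $\sigma_i$ have a common zero $P$. Suppose that
$P=W'\oplus\R e_0$. Then the $\Gamma$-invariant function
$\pi_{W'}x\cdot\nabla u$ is orthogonal to $\mathcal N$, and $\dim W'=d-1\geq2$.
This contradicts Proposition \ref{prop:dilation}. Therefore $P$ is a graph. In
particular $P\neq E$, which means that $k_0\geq1$, and the corresponding pair
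$(W,a)$ satisfies $b_i(W,a)=0$ for all $i$.
\end{proof}

\begin{remark}
The dimension $N-k$ in Theorem \ref{thm:systems}(i) is optimal. Let $x_1h(|x|)$
be a Dirichlet eigenfunction of the ball for the second eigenvalue $\lambda_2$.
Then $u=(x_1,\dots,x_k)h(|x|)$ solves $\Delta u+\lambda_2u=0$ and has index $k$,
and it is invariant under $O(W)$ only when $W$ is orthogonal to the first $k$
coordinate axes. The condition $N-k\geq3$ cannot be weakened for systems either:
in a planar annulus the Ginzburg--Landau energy has local minimizers of nonzero
degree, which have index $0$ and are not $O(2)$-invariant (cf.~\cite{RS}).
\end{remark}

\section{SCALAR EQUATIONS IN A BALL OR AN ANNULUS}

From now on $m=1$. The maximum principle is then available, and it lets us reduce
the axis of Theorem \ref{thm:systems} to a line.

\begin{theorem}\label{thm:ball}
Let $B\subset\R^N$ be a ball or an annulus, and let $f$ and $\partial_uf$ be
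continuous. Let $u$ be a bounded solution of $\Delta u+f(|x|,u)=0$ in $B$ with
zero Dirichlet or zero Neumann data. If $\ind(u)\leq N-3$, then $u$ is foliated
Schwarz symmetric. More precisely, either $u$ is radial, or it is strictly
decreasing in the polar angle on every sphere $\{|x|=r\}\subset B$, $r>0$.
\end{theorem}

The first steps of the proof are valid in both settings, and we state them so.
Consider all finite families, possibly empty, of pairs $(W_i,a_i)$ such that the
$W_i$ are pairwise orthogonal, $d_i=\dim W_i\geq3$, and $u$ is
$(W_i,a_i)$-symmetric. Among those for which $\sum d_i$ is largest, we fix one
with the least number $s$ of members. We call it the {\it maximal family}. In the
entire case we translate $u$ so that all the $a_i$ are $0$. We keep the notations
$\Gamma$, $A$, $\ell$, $k_0$ of Section 3 and write $\rho_i$, $\theta_i$ for the
polar coordinates in $W_i$. Proposition \ref{prop:axis} and maximality give
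\begin{equation}\label{k0}
k_0\geq\ell-2\ \text{ in the bounded case},\qquad
k_0\geq\ell-1\ \text{ in the entire case}.
\end{equation}

For a $\Gamma$-invariant function $g\in\HH$ we put
$$q_i(g)=Q(g)+(d_i-1)\int_B\rho_i^{-2}g^2\,dx,$$
which is finite by Hardy's inequality. The potential $V$ is $\Gamma$-invariant.
Averaging over the spheres, we find for unit vectors $v\in W_i$ and $v'\in W_j$,
$i\neq j$:
\begin{equation}\label{mode1}
d_i\,Q\big((v\cdot\theta_i)\,g\big)=q_i(g),
\end{equation}
\begin{equation}\label{mode2}
d_id_j\,Q\big((v\cdot\theta_i)(v'\cdot\theta_j)\,g\big)
=q_i(g)+(d_j-1)\int_B\rho_j^{-2}g^2\,dx .
\end{equation}

\begin{lemma}\label{lem:one}
Assume that $\ind(u)\leq N-3$ in the bounded case, or that $\ind(u)\leq N-2$ in
the entire case. Then $s=1$ and $q_1\geq0$. Moreover the functions $g$ with
$q_1(g)=0$ form a space of dimension at most one, and its nonzero elements have a
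strict constant sign on $B\setminus\{\rho_1=0\}$.
\end{lemma}

\begin{proof}
Suppose that for each $i$ there is a $\Gamma$-invariant $g_i$ with $q_i(g_i)<0$.
This is vacuously true if $s=0$. Let $v$ run over an orthonormal basis of $W_i$.
By (\ref{mode1}), $Q$ is negative on each of the functions $(v\cdot\theta_i)g_i$.
Such a function is odd under the reflection in $v^\perp$. This reflection
preserves $Q$, fixes all the other functions of this form, and fixes all
$\Gamma$-invariant functions. So these $\sum d_i=N-\ell$ functions are
$Q$-orthogonal to each other and to the $\Gamma$-invariant part of $\mathcal N$.
Therefore
$$\ind(u)\geq k_0+N-\ell .$$
By (\ref{k0}) this contradicts our assumption. Hence $s\geq1$ and, after
relabeling, $q_1\geq0$.

Suppose $s\geq2$. For unit vectors $v\in W_1$ and $v'\in W_2$, the rotation in
the plane of $v$ and $v'$ gives the Jacobi function
$$(v\cdot\theta_1)(v'\cdot\theta_2)\,g,\qquad
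g=\rho_1\partial_{\rho_2}u-\rho_2\partial_{\rho_1}u .$$
The function $g$ is $\Gamma$-invariant. It lies in $\HH$, since it is recovered
from these Jacobi functions by multiplying by components of $\theta_1$ and
$\theta_2$ and summing. The left-hand side of (\ref{mode2}) is zero, and
$q_1(g)\geq0$, so $g\equiv0$. Then $u$ is invariant under $O(W_1\oplus W_2)$,
which contradicts the minimality of $s$. Thus $s=1$.

As $q_1\geq0$, the functions with $q_1(g)=0$ form a linear space, and $|g|$
belongs to it whenever $g$ does. By minimality and averaging over $\Gamma$, its
elements are weak solutions of
$$\Delta h+\big(V-(d_1-1)\rho_1^{-2}\big)h=0$$
in the connected open set $B\setminus\{\rho_1=0\}$. They are continuous there,
and the strong maximum principle shows that $|g|$ is either positive on this set
or identically zero. Two functions of strict constant sign cannot be orthogonal
in $L^2$, so the space has dimension at most one.
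\end{proof}

In the situation of Lemma \ref{lem:one}, let $e\in A$ and let $v\in W_1$ be a
unit vector. The rotation in the plane of $e$ and $v$ gives the Jacobi function
\begin{equation}\label{ge}
(x\cdot e)\,\partial_vu-(x\cdot v)\,\partial_eu=(v\cdot\theta_1)\,g_e,\qquad
g_e=(x\cdot e)\,\partial_{\rho_1}u-\rho_1\partial_eu .
\end{equation}
As before, $g_e$ is a $\Gamma$-invariant element of $\HH$, and $q_1(g_e)=0$ by
(\ref{mode1}).

\begin{proof}[Proof of Theorem \ref{thm:ball}]
If $g_e\equiv0$ for some nonzero $e\in A$, then by (\ref{ge}) $u$ is invariant
under the rotations of $W_1\oplus\R e$. This contradicts the maximality of
$\sum d_i$. So the linear map $e\mapsto g_e$ is injective on $A$, and
Lemma \ref{lem:one} gives $\ell\leq1$.

If $\ell=0$, then $u$ is radial. If $\ell=1$, let $e$ be a unit vector spanning
$A$. Then $u$ depends only on $r=|x|$ and on the polar angle $\alpha$, defined by
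$x\cdot e=r\cos\alpha$ and $\rho_1=r\sin\alpha$, and
$\partial u/\partial\alpha=g_e$. By Lemma \ref{lem:one} this derivative has a
strict constant sign for $0<\alpha<\pi$. Replacing $e$ by $-e$ if necessary, we
make it negative.
\end{proof}

In particular, for $N\geq4$, every bounded local minimizer of the Cahn--Hilliard
energy with prescribed mass in a ball or an annulus is foliated Schwarz
symmetric. For $N\geq5$ the same is true of every solution of index two, such as
those produced by nodal minimization.

\begin{remark}
The bound $N-3$ cannot be replaced by $N+1$. The lowest Dirichlet eigenfunction
of the ball of the form $x_1x_2h(|x|)$ solves a linear equation, has index $N+1$,
and is not foliated Schwarz symmetric. Our argument stops at $N-3$ because the
sum in (\ref{trace}) has the wrong sign for $d=2$.
\end{remark}

\section{SCALAR EQUATIONS IN $\R^N$}

In the whole space the translations provide one more Jacobi function, and this
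removes the axis altogether.

\begin{theorem}\label{thm:entire}
Let $f\in C^1(\R)$ satisfy $f(0)=0$ and $f'(0)<0$, and let $u$ be a bound state
of $\Delta u+f(u)=0$ in $\R^N$. If $\ind(u)\leq N-2$, then $u$ is radial about
some point, is strictly monotone in the distance to that point, and does not
change sign.
\end{theorem}

\begin{proof}
We use the maximal family of Section 4. By Lemma \ref{lem:one} we have $s=1$ and
$q_1\geq0$. For a unit vector $v\in W_1$, the translation along $v$ gives the
Jacobi function $\partial_vu=(v\cdot\theta_1)\,\partial_{\rho_1}u$. So
$q_1(\partial_{\rho_1}u)=0$ by (\ref{mode1}). Also $\partial_{\rho_1}u\not\equiv0$,
because $u$ is nonzero and tends to $0$ at infinity.

Suppose that $A$ contains a unit vector $e$. By Lemma \ref{lem:one},
$g_e=c\,\partial_{\rho_1}u$ for some $c\in\R$. In view of (\ref{ge}), this reads
$$(x\cdot e-c)\,\partial_vu-(x\cdot v)\,\partial_eu=0
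\qquad\text{for all } v\in W_1 .$$
Hence $u$ is $(W_1\oplus\R e,\,ce)$-symmetric, which contradicts the maximality
of $\sum d_i$. Therefore $W_1=\R^N$ and $u$ is radial. By Lemma \ref{lem:one} its
radial derivative has a strict constant sign away from the center. As $u$ tends
to $0$ at infinity, it does not change sign.
\end{proof}

Thus, for every such $f$, a bound state which is not radial, or which changes
sign, has index at least $N-1$.

\begin{remark}
Theorem \ref{thm:entire} covers scalar bound states of index one for $N\geq3$.
For $N=2$ they are radial as well, by a direct transcription of the nodal
argument of \cite[Theorem 4.1]{S}. Let $p$ be a maximum point of $|u|$ and let
$w$ be the Jacobi function of the rotations about $p$. Then $w(p)=0$ and
$\nabla w(p)=0$. If $w\not\equiv0$, the theorem of Hartman and Wintner \cite{HW}
shows that $p$ is surrounded by at least four sectors in which $w$ has
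alternating signs. By the Jordan curve theorem, $w$ has at least three nodal
domains. The form $Q$ vanishes on the span of the restrictions of $w$ to two of
them, and some nonzero element of this span is orthogonal to $\mathcal N$. By
(\ref{stability}) this element is a Jacobi function. It vanishes on the third
domain, contrary to unique continuation. So $w\equiv0$.
\end{remark}

\end{document}
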